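\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{SConjecture}[subsection]{Singer's Conjecture}
\newtheorem{WConjecture}[subsection]{The Weighted Singer Conjecture}
\newtheorem{MTheorem}[subsection]{The Main Theorem}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[subsection]{Remark}

\newcommand{\gS}{\Sigma}
\newcommand{\gs}{\sigma}
\newcommand{\go}{\omega}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tate}{\widehat{T}}
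\newcommand{\Des}{\operatorname{Des}}
\numberwithin{equation}{section}

\begin{document}

\title{The weighted $\ell^2$-homology of Coxeter groups with flag nerve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(W,S)$ be a Coxeter system whose nerve is a flag triangulation of $\BS^{n-1}$, and let $\gS$ be its Davis complex. We prove the weighted Singer conjecture of Davis, Dymara, Januszkiewicz and Okun for $(W,S)$, for every $n$ and arbitrary edge labels: the reduced $L^2_\bq$-cohomology of $\gS$ vanishes below the middle dimension for $\bq\geq\bone$, and above it for $\bq\leq\bone$. For $\bq>\bone$ we obtain a spectral gap below the middle dimension. We first treat the unweighted cohomology of all intersections of walls, by Smith theory over a division ring of characteristic two. We then pass to weighted cohomology by thickening the walls with a graph product, and finally build a chain contraction directed away from the base chamber.
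\end{abstract}

\section{Introduction}

We begin with the classical form of the problem.

\begin{SConjecture}\label{conj:singer}
The universal cover of a closed aspherical $n$-manifold has no reduced $\ell^2$-homology outside dimension $\frac n2$.
\end{SConjecture}

Coxeter groups supply many such manifolds. Let $(W,S)$ be a Coxeter system with $S$ finite. Its \emph{nerve} $L$ has a simplex for each nonempty $T\subseteq S$ generating a finite subgroup $W_T$, and $W$ acts properly and cocompactly on the contractible Davis complex $\gS$. Call $L$ a \emph{generalized homology $(n-1)$-sphere} if it is a homology manifold with the homology of $\BS^{n-1}$; any triangulation of $\BS^{n-1}$ qualifies. In this case $\gS$ is a homology $n$-manifold.

Let $\bq=(q_s)_{s\in S}$ be positive reals, with $q_s=q_{s'}$ for conjugate $s,s'$. Inequalities between such tuples, strict or not, are required in every coordinate. Dymara \cite{dymara} and Davis, Dymara, Januszkiewicz and Okun \cite{ddjo} associate to $\bq$ the reduced weighted cohomology spaces $\cH^k_\bq(\gS)$, which are isomorphic to the corresponding homology spaces. For $\bq=\bone$ these are the usual reduced $\ell^2$-cohomology spaces $\cH^k(\gS)$. When $\bq$ is the thickness of a building of type $(W,S)$, they compute its $\ell^2$-Betti numbers. The following is posed in \cite[\S14]{ddjo}.

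\begin{WConjecture}\label{conj:weighted}
Suppose $L$ is a generalized homology $(n-1)$-sphere. Then $\cH^k_\bq(\gS)=0$ for $k>\frac n2$ and $\bq\leq\bone$. Equivalently, by Poincar\'e duality, $\cH^k_\bq(\gS)=0$ for $k<\frac n2$ and $\bq\geq\bone$.
\end{WConjecture}

For $\bq=\bone$ and $n=4$, this was proved by Davis and Okun \cite{do} for right-angled groups, by Schroeder \cite{schroeder} for even groups with flag nerve, and by Okun and Schreve \cite{os} for all Coxeter groups. The preprint \cite{openai} treats all closed aspherical $4$-manifolds. In higher dimensions, Avramidi, Okun and Schreve handle right-angled groups on barycentric subdivisions when $n$ is even \cite{aos25}, and reduce a mod $2$ version of the right-angled PL case to minimal triangulations \cite{aos26}.

For general $\bq$, the right-angled case with $n\leq4$ is in \cite{ddjo}. Mogilski \cite{mogilski} settled $n=3$, apart from nine groups, and $n=4$ for a class containing the flag nerves. For $n\geq5$ there are results on right-angled groups whose nerves are barycentric subdivisions; see \cite{okun} (with the correction noted in \cite{aos25}) and \cite{ms}. We keep the flag hypothesis of \cite{schroeder,mogilski} and remove the restrictions on the dimension, the labels and the weights.

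\begin{MTheorem}\label{t:main}
Conjecture \ref{conj:weighted} holds, for every $n$, whenever $L$ is flag. Moreover, in this case the weighted Laplacian on $k$-cochains is invertible for $\bq>\bone$ and $k<\frac n2$.
\end{MTheorem}

By \cite[\S13]{ddjo}, this has the following consequence. It applies, for instance, to the buildings of Kac--Moody groups over finite fields with these Weyl groups.

\begin{Cor}
Let $L$ be a flag generalized homology $(n-1)$-sphere. A building of type $(W,S)$ with finite thickness and a chamber transitive automorphism group has vanishing $\ell^2$-Betti numbers in all dimensions less than $\frac n2$.
\end{Cor}

The passage from $\bq=\bone$ to other weights has nothing to do with manifolds. Call a set $A$ of pairwise intersecting walls of $\gS$ a \emph{clique}, and let $\gS^A$ be the intersection of these walls, with $\gS^\emptyset=\gS$. Consider the following condition on unweighted cohomology:
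\begin{equation}\tag{$V_k$}
\cH^i(\gS^A)=0\quad\text{for every clique $A$ and every $i\leq k-|A|$.}
\end{equation}

\begin{Theorem}\label{t:transfer}
Let $(W,S)$ be any Coxeter system with flag nerve which satisfies $(V_k)$, and let $j\leq k$. Then $\cH^j_\bq(\gS)=0$ for all $\bq\geq\bone$, and the weighted Laplacian on $j$-cochains is invertible for all $\bq>\bone$.
\end{Theorem}

The walls cannot be left out of the hypothesis. For the infinite dihedral group $\cH^*(\gS)=0$, yet $\cH^1_\bq(\gS)\neq0$ when $\bq>\bone$. The same group has no spectral gap at $\bq=\bone$.

In Section \ref{s:unweighted} we verify $(V_k)$ for homology manifolds and $k<\frac n2$. This step does not use flagness, so it gives the case $\bq=\bone$ of Conjecture \ref{conj:weighted} for all nerves. In Section \ref{s:thick} we attach a finite cyclic group to each wall and form a cochain complex $\cF$ whose reduced cohomology vanishes by $(V_k)$. We show that every exponentially decaying cocycle on $\gS$ lifts to $\cF$. It follows that such a cocycle is a limit of coboundaries, but only for a smaller weight. In Section \ref{s:weighted} we remove this loss and obtain the gap. Flagness is used only through Lemmas \ref{l:clique} and \ref{l:bounded}. We do not prove Conjecture \ref{conj:weighted} for non-flag nerves when $\bq\neq\bone$.

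Several ideas are borrowed. Induction along a hierarchy is used for this problem in \cite{do,os}, and division ring coefficients in \cite{aos24,aos25}. Squaring in characteristic two was suggested by the van Kampen obstruction, as used in \cite{ados}, and by the anisotropy method of Papadakis and Petrotou \cite{pp}. Lemma \ref{l:tree} is in the spirit of \cite{bd} and of the graphs of division rings in \cite{fsp}. The complex $\cF$ is modelled on right-angled buildings, and the alternating sums in Lemma \ref{l:extend} go back to Solomon \cite{solomon}.

\section{Coxeter systems, walls and the complex $\gS$}

\noindent\textbf{Walls.}
Our reference is \cite{davis}. The complex $\gS$ is the geometric realization of the poset of cosets $wW_T$ with $W_T$ finite. It is a union of chambers $wK$, which we identify with the elements of $W$. We write $o$ for the identity chamber. A \emph{wall} $H$ is the fixed subcomplex of a reflection $r_H$. It bounds two closed half-spaces, each a union of chambers.

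Two distinct walls \emph{cross} if they intersect. This happens exactly when their reflections generate a finite group, and then each of the four intersections of their half-spaces contains a chamber. If two walls are disjoint, one of the four intersections is empty and the other three contain chambers.

Write $v\leq x$ if $\ell(x)=\ell(v)+\ell(v^{-1}x)$, that is, if every wall separating $o$ from $v$ separates $o$ from $x$. The walls separating $o$ from $x$ are partially ordered by inclusion of their half-spaces containing $o$. Incomparable walls cross, and a minimal gallery from $o$ to $x$ meets the walls in an order extending this one.

The chambers containing a simplex $\gs$ form a finite coset. Let $v_\gs$ be its longest element, and put $\ell(\gs)=\ell(v_\gs)$. Every element of the coset is $\leq v_\gs$. If $\tau$ is a face of $\gs$, then $v_\gs\leq v_\tau$, and each wall separating $v_\gs$ from $v_\tau$ contains $\tau$.

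For a set $A$ of walls, let $W_A=\langle r_H\mid H\in A\rangle$. Let $N$ be the largest order of a finite subgroup of $W$.

\begin{Lem}\label{l:clique}
Suppose $L$ is flag. Then $W_A$ is finite for every clique $A$. In particular $|A|\leq N$.
\end{Lem}
\begin{proof}
It suffices to treat finite $A$. Choose $T\subseteq S$ minimal such that $W_T$ contains a conjugate of $W_A$. If $W_T$ is infinite, flagness gives $s,t\in T$ with $m_{st}=\infty$. Then $W_T$ is an amalgam of $W_{T-s}$ and $W_{T-t}$. The generators $r_H$ and their pairwise products have finite order, so the conjugate of $W_A$ fixes a vertex of the Bass--Serre tree \cite[I.6.5]{serre}. This contradicts minimality.
\end{proof}

\noindent\textbf{The cube complex.}
We use the vertices of the cube complex of Niblo and Reeves \cite{nr}. A \emph{vertex} $p$ is a choice of a half-space $p(H)$ for every wall $H$, such that any two chosen half-spaces share a chamber and all but finitely many contain $o$. Write $\bar p(H)$ for the opposite half-space. Every chamber determines a vertex. Let $d(p,p')$ be the number of walls on which $p$ and $p'$ differ. A wall $H$ is \emph{adjacent} to $p$ if $p(H)$ contains no $p(J)$ with $J\neq H$.

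\begin{Lem}\label{l:bounded}
Suppose $L$ is flag. There is a constant $c$ such that $d(p,up)\leq c$ whenever $A$ is a clique of walls adjacent to $p$ and $u\in W_A$.
\end{Lem}
\begin{proof}
The cube complex is locally finite. The action of $W$ on it is cocompact provided $W$ has no irreducible affine special subgroup of rank at least $3$ \cite{nr,cm}. Such a subgroup is infinite and has all its $m_{st}$ finite, so flagness excludes it. Hence there are finitely many orbits of pairs $(p,A)$, and Lemma \ref{l:clique} finishes the proof.
\end{proof}

Let $\gamma_Hp$ be the vertex obtained from $p$ by reversing all walls $J$ with $p(J)\subseteq p(H)$. It is the vertex nearest to $p$ on the other side of $H$, and $H$ is adjacent to it. If $H$ and $H'$ cross, then $\gamma_H$ does not reverse $H'$, and $\gamma_H\gamma_{H'}p=\gamma_{H'}\gamma_Hp$. Indeed, both composites reverse exactly those $J$ for which $p(J)$ lies in $p(H)$ or in $p(H')$.

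For a simplex $\gs$, let $d(p,\gs)$ be the number of walls $H$ with $\gs\subseteq\bar p(H)$. This function is $W$-invariant, $d(o,\gs)=\ell(\gs)$, and
\begin{equation}\label{e:lip}
|d(p,\gs)-d(p',\gs)|\leq d(p,p').
\end{equation}

\begin{Lem}\label{l:sum}
Suppose $L$ is flag, and let $Q>1$. For every vertex $p$ and simplex $\gs$,
\[
\sum_{H:\ \gs\subseteq\bar p(H)}Q^{d(\gamma_Hp,\gs)}\leq\frac{NQ}{Q-1}\,Q^{d(p,\gs)}.
\]
\end{Lem}
\begin{proof}
Let $\gs\subseteq\bar p(H)$. If $\gamma_H$ reverses $J\neq H$, then $p(J)$ is disjoint from $\bar p(H)$. So $J$ is counted by $d(p,\gs)$ and not by $d(\gamma_Hp,\gs)$. Thus
\[
d(\gamma_Hp,\gs)\leq d(p,\gs)+1-d(p,\gamma_Hp).
\]
If two walls $H,H'$ in the sum are disjoint, then one of $p(H),p(H')$ contains the other, so $d(p,\gamma_Hp)\neq d(p,\gamma_{H'}p)$. Hence the walls with $d(p,\gamma_Hp)=i$ form a clique, and there are at most $N$ of them. Now sum over $i\geq1$.
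\end{proof}

\noindent\textbf{Weighted chains and cochains.}
For a reduced expression $w=s_1\cdots s_l$, put $q_w=q_{s_1}\cdots q_{s_l}$. Let $L^2_\bq$ be the complex of real simplicial cochains $\go$ on $\gS$, and $E_\bq$ the complex of possibly infinite real chains $y$, for which
\[
\sum_\gs|\go(\gs)|^2q_{v_\gs}<\infty,\qquad\text{respectively}\qquad\sum_\gs|y(\gs)|^2q_{v_\gs}^{-1}<\infty.
\]
With the ordinary operators $\delta$ and $\partial$, these are dual Hilbert complexes, and $\cH^*_\bq(\gS)$ is the reduced cohomology of $L^2_\bq$. When every $q_s$ equals $Q$, we write $L^2_Q$ and $E_Q$.

In \cite{ddjo} the shortest chamber containing $\gs$ is used in place of $v_\gs$, which gives an equivalent norm. Nothing we assert depends on this choice. In particular, the Laplacian is invertible in degree $j$ exactly when the unreduced cohomology in degree $j$ vanishes and $\delta$ has closed range on $j$-cochains.

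We need two facts from \cite[\S\S7, 14]{ddjo}. First, the von Neumann dimension of $\cH^k_\bq(\gS)$, which is zero only when the space is zero, is continuous in $\bq$. Second, if $L$ is a generalized homology $(n-1)$-sphere, then $\cH^k_\bq(\gS)\cong\cH^{n-k}_{\bq^{-1}}(\gS)$.

\section{The $\ell^2$-homology of $\gS^A$}\label{s:unweighted}

In this section $\BF=\BF_2$, and unadorned tensor products are over $\BF$. Right-angled Artin groups are finitely generated. Our goal is the following.

\begin{Theorem}\label{t:raag}
Let $\Gamma$ be a subgroup of a right-angled Artin group. Suppose $\Gamma$ acts freely, simplicially and cocompactly on a contractible simplicial complex $Y$ which is an $\BF$-homology $n$-manifold. Then $\cH^j(Y)=0$ for $j<\frac n2$.
\end{Theorem}

\noindent\textbf{Division rings.}
A subgroup $G$ of a right-angled Artin group is residually torsion-free nilpotent \cite{dk}. We use the following results.
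\begin{enumerate}
\item[(D1)] The ring $\BF G$ embeds in a division ring $D_G$, generated by $\BF G$, which is \emph{universal}: the rank of a matrix over $\BF G$, computed in any division ring to which $\BF G$ maps, is at most its rank over $D_G$. For $G'\leq G$, the division subring generated by $\BF G'$ is $D_{G'}$. See \cite[Corollary 1.3]{jz} and \cite{hughes}.
\item[(D2)] A homomorphism from $\BF G$ to a division ring which gives every matrix the same rank as $D_G$ extends to $D_G$. Every element of $D_G$ is an entry of the inverse of a square matrix over $\BF G$ \cite[Chapter 7]{cohn}.
\item[(D3)] The tensor ring of a bimodule over a division ring is a free ideal ring, and hence embeds in a division ring \cite[Chapters 2 and 7]{cohn}.
\item[(D4)] For a free cocompact $G$-complex $Y$, the $j$th $\ell^2$-Betti number is at most the dimension of $H_j(D_G\otimes_{\BF G}C_*(Y;\BF))$ over $D_G$. This follows from \cite[Theorem 3.6]{aos24} and universal coefficients; see \cite[\S2]{aos25} and \cite[\S3]{aos26}.
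\end{enumerate}

The map $g\mapsto g^{-1}$ extends to an anti-automorphism $a\mapsto a^*$ of $D_G$ whose square is the identity. To see this, consider the induced map $\BF G\to D_G^{\mathrm{op}}$. It gives a matrix the $D_G$-rank of its conjugate transpose. Applying (D1) to the matrix and to its conjugate transpose shows that the two ranks agree, so (D2) applies.

Put $D=D_G$, regarded as a left $G$-module. Tensor products of modules carry the diagonal action, and a subscript $G$ denotes coinvariants.

\begin{Lem}\label{l:tree}
Let $G$ act on an oriented tree with vertex set $\cV$ and edge set $\cE$. Then the boundary map
\[
\partial\colon(\BF\cE\otimes D\otimes D)_G\to(\BF\cV\otimes D\otimes D)_G
\]
is injective.
\end{Lem}
\begin{proof}
For a $G$-set $Z$, let $M(Z)$ be the $D$-bimodule obtained from $D\otimes\BF Z\otimes D$ by imposing the relations $ag[z]b=a[gz]gb$. The map $z\otimes a\otimes b\mapsto a^*[z]b$ identifies $(\BF Z\otimes D\otimes D)_G$ with $M(Z)$. By (D3), there is a division ring $F$ containing $D$ and the bimodule $M(\cE)$. In $F$ we have $g[e]g^{-1}=[ge]$.

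Let $s$ be a central variable. For $v,w\in\cV$, let $u(v,w)\in F[[s]]$ be the ordered product of the elements $(1+s[e])^{\pm1}$ along the geodesic from $v$ to $w$, with exponents given by the orientation. Let $y(v,w)$, the sum of these $[e]$, be its coefficient of $s$. Then
\[
u(v,w)u(w,z)=u(v,z),\qquad gu(v,w)g^{-1}=u(gv,gw).
\]
So for a fixed vertex $x$, the formula $\rho(g)=u(x,gx)g$ defines a homomorphism $\rho\colon\BF G\to F[[s]]$, which reduces modulo $s$ to the inclusion.

If a square matrix over $\BF G$ is invertible over $D$, its image under $\rho$ is invertible over $F[[s]]$. Ranks over $F((s))$ are therefore at least ranks over $D$, and by (D1) they are equal. By (D2), $\rho$ extends to $D$, takes values in $F[[s]]$, and has the form $\rho(a)=a+s\,\xi(a)+\cdots$. Here $\xi\colon D\to F$ is a derivation with $\xi(g)=y(x,gx)g$.

Define an additive map $\psi\colon M(\cV)\to F$ by
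\[
\psi(a[v]b)=\xi(a)b+a\,y(x,v)\,b.
\]
It respects the relations, since
\[
\psi(ag[v]b)=\xi(a)gb+a\bigl(y(x,gx)+y(gx,gv)\bigr)gb=\psi(a[gv]gb).
\]
Finally, $\psi\partial(a[e]b)=a[e]b$. So $\psi\partial$ is the inclusion of $M(\cE)$ in $F$.
\end{proof}

\noindent\textbf{Tate cohomology.}
Let $X$ be a bounded complex of $\BF$-vector spaces, with differential $d$ and an involution $\iota$ commuting with $d$. Then $(d+1+\iota)^2=0$. Let $\Tate(X)$ be the homology of the ungraded space $\bigoplus_iX_i$ under $d+1+\iota$; this is Tate hypercohomology of $\BZ/2$. Short exact sequences of complexes give exact triangles, and $\Tate$ commutes with direct sums of uniformly bounded complexes.

We have $\Tate(X)=0$ if every $X_i$ is a free $\BF[\BZ/2]$-module, as one sees by filtering by degree. Also $\Tate(X)=0$ if $X$ is acyclic, since $X$ is then a finite extension of cones of identity maps. Hence equivariant quasi-isomorphisms induce isomorphisms on $\Tate$.

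Let $P\to\BF$ be a free resolution of finite length by right $\BF G$-modules. For a left $\BF G$-module $V$, let $\iota$ exchange the factors of $V\otimes V$. Call $V$ \emph{tame} if the augmentation
\[
P\otimes_{\BF G}(V\otimes V)\longrightarrow(V\otimes V)_G
\]
induces an isomorphism on $\Tate$. This does not depend on $P$. A direct sum $\bigoplus V_i$ of tame modules is tame, because $\iota$ exchanges $V_i\otimes V_j$ and $V_j\otimes V_i$ for $i\neq j$, so that these summands contribute nothing to $\Tate$ on either side.

\begin{Proposition}\label{p:tame}
For every subgroup $G$ of a right-angled Artin group, the $G$-module $D_G$ is tame.
\end{Proposition}
\begin{proof}
Induct on the number $m$ of generators of the Artin group. For $m=0$ the augmentation is a quasi-isomorphism. For $m>0$, the Artin group is an HNN extension of a right-angled Artin group on $m-1$ generators. Hence $G$ acts on an oriented tree, and every vertex or edge stabilizer $G'$ embeds in the smaller group. By (D1), $D=D_G$ is a direct sum of copies of $D_{G'}$ as a $G'$-module. So it is tame over $G'$.

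Tensor the exact sequence $0\to\BF\cE\to\BF\cV\to\BF\to0$ with $D\otimes D$, and apply $P\otimes_{\BF G}-$. This gives a short exact sequence of complexes. It maps by augmentations to the sequence of coinvariants, which is short exact by Lemma \ref{l:tree}. For each orbit $G/G'$ in $\cE$ or $\cV$ we have
\[
P\otimes_{\BF G}(\BF[G/G']\otimes D\otimes D)\cong P\otimes_{\BF G'}(D\otimes D),
\]
compatibly with $\iota$. So the first two augmentations induce isomorphisms on $\Tate$. By the five lemma, so does the third.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:raag}]
After barycentric subdivision, $Y$ is the realization of a poset on which $\Gamma$ acts. Triangulate $Y\times Y$ using the product poset. With $D=D_\Gamma$, and chains taken over $\BF$, put
\begin{gather*}
C=\Hom_\Gamma(C_*(Y),D),\qquad X=\Hom_\Gamma(C_*(Y),D\otimes D),\\
Z=\Hom_{\Gamma\times\Gamma}(C_*(Y\times Y),D\otimes D).
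\end{gather*}
Let $\iota$ exchange the factors of $C\otimes C$, of $Y\times Y$ and of $D\otimes D$. There are $\iota$-equivariant chain maps
\[
C\otimes C\longleftarrow Z\longrightarrow X.
\]
The first is dual to the shuffle map and is a quasi-isomorphism. The second is restriction to the diagonal, and is surjective. A $(\Gamma\times\Gamma)$-orbit of simplices of $Y\times Y$ is preserved by $\iota$ only if it contains a diagonal simplex, because $\iota$ respects the order of vertices. So the kernel of the second map consists of free $\BF[\BZ/2]$-modules. Both maps therefore induce isomorphisms on $\Tate$.

For a cochain complex $B$, let $B'\subseteq B$ be the subcomplex consisting of all cochains of degree less than $n-1$ and the cocycles of degree $n-1$. By Poincar\'e duality, $P_i=C^{n-i}_c(Y;\BF)$ is a finite free resolution of $\BF$, and $X=P\otimes_{\BF\Gamma}(D\otimes D)$. Proposition \ref{p:tame} thus says that $X\to H^n(X)$ induces an isomorphism on $\Tate$. This map kills $X'$, so $\Tate(X')\to\Tate(X)$ is zero. Since $Z'\to(C\otimes C)'$ is again a quasi-isomorphism, it follows that
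\begin{equation}\label{e:zero}
\Tate((C\otimes C)')\longrightarrow\Tate(C\otimes C)\quad\text{is zero.}
\end{equation}

Suppose $x\in C^j$ is a cocycle which is not a coboundary, with $2j<n$. Then $x\otimes x$ is an $\iota$-invariant cocycle in $(C\otimes C)'$. Choose an $\BF$-linear functional $\lambda$ on $C^j$ which kills coboundaries and has $\lambda(x)=1$. Then $\lambda\otimes\lambda$ is an equivariant chain map from $C\otimes C$ to $\BF$, placed in degree $2j$. It sends $x\otimes x$ to the nonzero element of $\Tate(\BF)=\BF$, contradicting (\ref{e:zero}). So $H^j(C)=0$. Since $C$ is the $D$-dual of $D\otimes_{\BF\Gamma}C_*(Y)$, the theorem follows from (D4).
\end{proof}

\begin{Cor}\label{c:flats}
Let $L$ be a generalized homology $(n-1)$-sphere, not necessarily flag, and let $A$ be a set of walls with $W_A$ finite. Then $\cH^i(\gS^A)=0$ for $2i<n-|A|$. In particular, $\cH^i(\gS)=0$ for $i\neq\frac n2$.
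\end{Cor}
\begin{proof}
The subcomplex $\gS^A$ is the fixed set of $W_A$. It is nonempty and convex in Moussong's CAT(0) metric \cite[Chapter 12]{davis}, hence contractible.

A point of $\gS^A$ lies in the interior of a Coxeter cell, say of type $T$. Near this point, $\gS$ is the product of the open cell with the cone on the link of $T$ in $L$. This cone is a homology manifold of dimension $n-|T|$. The group $W_A$ acts trivially on the cone, and it acts on the cell as a linear group generated by $|A|$ reflections. So $\gS^A$ is a homology manifold of dimension at least $n-|A|$.

Each simplex lies on finitely many walls, so there are finitely many $W$-orbits of pairs $(\gs,wA)$ with $\gs\subseteq w\gS^A$. Hence the stabilizer of $A$ acts cocompactly on $\gS^A$. By Haglund and Wise \cite{hw}, a finite index subgroup of $W$ embeds in a right-angled Artin group. Its intersection with the stabilizer is torsion-free, so it acts freely and cocompactly on $\gS^A$. Now apply Theorem \ref{t:raag}. The last assertion follows by Poincar\'e duality.
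\end{proof}

\section{The $\ell^2$-homology of the thickened complex $\cF$}\label{s:thick}

From now on $L$ is flag and coefficients are real.

\medskip\noindent\textbf{Thickening the walls.}
Fix an integer $m\geq2$, to be chosen later. For each wall $H$, take a cyclic group $G_H$ of order $m$. Let $G$ be their graph product, in which $G_H$ and $G_{H'}$ commute when $H$ and $H'$ cross. The group $W$ acts on $G$ by permuting the factors. Let $a_H=\frac1m\sum_{\gamma\in G_H}\gamma$. Right multiplication by $a_H$ is an orthogonal projection of $\ell^2(G)$.

Let $\cF$ be the complex of square summable cochains $f$ on $\gS$, with values in $\ell^2(G)$, such that
\begin{equation}\label{e:condition}
f(\gs)a_H=0\quad\text{whenever }\gs\subseteq H.
\end{equation}

\begin{Lem}\label{l:Facyclic}
If $(V_k)$ holds, the reduced cohomology of $\cF$ vanishes in degree $k$.
\end{Lem}
\begin{proof}
For a clique $A$, the projections $a_H$ with $H\in A$ commute. Let $a_A$ be their product. Let $\cF^j$ be the Hilbert complex of square summable families $(f_A)$, indexed by ordered cliques of size $j$ and alternating in the order, where $f_A$ is a cochain on $\gS^A$ with values in $\ell^2(G)a_A$. Define chain maps $d\colon\cF^j\to\cF^{j+1}$ by
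\[
(df)_{H_0\dots H_j}(\gs)=\sum_{i}(-1)^if_{H_0\dots\widehat{H_i}\dots H_j}(\gs)\,a_{H_i}.
\]
We claim that $0\to\cF\to\cF^0\to\cdots\to\cF^N\to0$ is exact. Fix $\gs$. The walls containing $\gs$ form a clique, so we may split $\ell^2(G)$ into the joint eigenspaces of their projections. On the eigenspace where exactly the $a_H$ with $H\in B$ act as the identity, $\cF^\bullet$ is the augmented cochain complex of the simplex with vertex set $B$. This is exact unless $B=\emptyset$, and the eigenspace for $B=\emptyset$ is the one singled out by (\ref{e:condition}). Since $|B|\leq N$, these finite complexes have uniformly bounded contractions. The claim follows.

The group $G\rtimes W$ acts on all these complexes by $(\gamma w\cdot f)(\gs)=\gamma\cdot w(f(w^{-1}\gs))$, with $w$ also permuting the cliques. All the maps are equivariant. The group $W$ acts on the pairs $(\gs,A)$ with $\gs\subseteq\gS^A$ with finitely many orbits and finite stabilizers. So every term is a finitely generated Hilbert module over the von Neumann algebra of $G\rtimes W$.

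Break the sequence into short exact sequences, and apply the weakly exact cohomology sequence \cite[Theorem 1.21]{luck}. We get
\[
\dim\cH^k(\cF)\leq\sum_j\dim\cH^{k-j}(\cF^j).
\]
As a Hilbert complex, $\cF^j$ is a Hilbert sum of copies of $\ell^2C^*(\gS^A)$ with $|A|=j$. So the right side is zero by $(V_k)$.
\end{proof}

Put $\theta=(m-1)^{-1/2}$ and $Q_m=1+\theta^2=\frac m{m-1}$. Define $u_H\in\ell^2(G_H)$ by
\begin{equation}\label{e:u}
1+\theta u_H=Q_m(1-a_H).
\end{equation}
Then $u_H=-\theta\sum_{1\neq\gamma\in G_H}\gamma$ is a unit vector supported off the identity.

Let $W^\sharp$ be the right-angled Coxeter group with one generator for each wall, two generators commuting when the walls cross. We denote the generators by the walls themselves, and word length by $|g|$. Any two reduced words for $g\in W^\sharp$ differ by commutations. So for a reduced word $g=H_1\cdots H_j$, the element $u_g=u_{H_1}\cdots u_{H_j}$ is well defined. By the normal form theorem for graph products, the $u_g$ are orthonormal in $\ell^2(G)$.

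\medskip\noindent\textbf{From $\cF$ to weighted cochains.}
For a simplex $\gs$, let $I(\gs)$ be the set of the $\ell(\gs)$ walls separating $o$ from $v_\gs$. Order it along a minimal gallery from $o$ to $v_\gs$, and put
\[
b_\gs=\prod_{H\in I(\gs)}(1-a_H).
\]
This is independent of the gallery, since incomparable walls cross. For $B\subseteq I(\gs)$, let $g_B\in W^\sharp$ be the ordered product of the walls in $B$. These words are reduced, and they represent distinct elements. By (\ref{e:u}),
\begin{equation}\label{e:b}
b_\gs=Q_m^{-\ell(\gs)}\sum_{B\subseteq I(\gs)}\theta^{|B|}u_{g_B},\qquad\|b_\gs\|^2=Q_m^{-\ell(\gs)}.
\end{equation}

\begin{Lem}\label{l:down}
The formula $\bar f(\gs)=\langle f(\gs),b_\gs\rangle$ defines a bounded cochain map $\cF\to L^2_{Q_m}$.
\end{Lem}
\begin{proof}
Boundedness follows from (\ref{e:b}). If $\tau$ is a face of $\gs$, then $b_\tau$ is $b_\gs$ multiplied on the right by factors $1-a_H$ with $\tau\subseteq H$. By (\ref{e:condition}), $\langle f(\tau),b_\tau\rangle=\langle f(\tau),b_\gs\rangle$. Hence $\delta\bar f=\overline{\delta f}$.
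\end{proof}

\noindent\textbf{From weighted cochains to $\cF$.}
To go the other way, we must extend cocycles across several crossing walls at once.

\begin{Lem}\label{l:extend}
Let $A$ be a nonempty clique, and let $U$ be a union of half-spaces, one for each wall of $A$. There is a chain map $\rho\colon C_*(\gS)\to C_*(U)$ which is the identity on $C_*(U)$, such that $\rho(\gs)$ is a combination of simplices in $W_A\gs$, with coefficients bounded in terms of $N$.
\end{Lem}
\begin{proof}
We may assume that some chamber is not in $U$. The walls of the finite reflection group $W_A$ cut $\gS$ into regions; let $R$ be the closed region containing that chamber. The reflections in the walls bounding $R$ form a set $S'$ of Coxeter generators for $W_A$. The region $R$ is a strict fundamental domain, and the stabilizer in $W_A$ of a simplex of $R$ is generated by the elements of $S'$ fixing it \cite[Chapters 4 and 5]{davis}. In this proof, length and order refer to $(W_A,S')$.

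We have $uR\subseteq U$ exactly when some wall of $A$ separates $R$ from $uR$. So $U=YR$ for a nonempty, upward closed set $Y\subseteq W_A$. Add the remaining elements of $W_A$ to $Y$ one at a time, in order of decreasing length. It suffices to retract $YR\cup uR$ onto $YR$ when $u\notin Y$ and both $Y$ and $Y\cup\{u\}$ are upward closed.

Let $T=\{s\in S'\mid us>u\}$, and let $W'$ be the subgroup generated by $T$. Then $u$ is the shortest element of $uW'$, so $uw\in Y$ for $1\neq w\in W'$. For $\gs\subseteq R$, the simplex $u\gs$ lies in $YR$ exactly when $u$ is not longest in its coset of the stabilizer of $\gs$, that is, when some $s\in T$ fixes $\gs$. Define
\[
\rho(u\gs)=u\gs-\sum_{w\in W'}(-1)^{\ell(w)}uw\gs.
\]
This is a chain map from $uR$ to $YR$. If some $s\in T$ fixes $\gs$, the sum vanishes. So $\rho$ extends by the identity on $YR$.
\end{proof}

\begin{Proposition}\label{p:lift}
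Let $Q>1$. For all sufficiently large $m$, every cocycle $\go\in L^2_Q$ equals $\bar f$ for some cocycle $f\in\cF$.
\end{Proposition}
\begin{proof}
For a reduced word $g=H_1\cdots H_j$ in $W^\sharp$, put $p_g=\gamma_{H_j}\cdots\gamma_{H_1}o$. This depends only on $g$, because $\gamma_H$ and $\gamma_{H'}$ commute for crossing walls. The set $\Des(g)=\{H\mid|gH|<|g|\}$ is a clique. For $H\in\Des(g)$ we have $p_g=\gamma_Hp_{gH}$, so $H$ is adjacent to $p_g$. For distinct $H,H'\in\Des(g)$ we have
\begin{equation}\label{e:sides}
H'\in\Des(gH)\qquad\text{and}\qquad p_{gH}(H')=p_g(H').
\end{equation}

\textbf{Step 1.} We construct cocycles $\go_g$ on $\gS$, with $\go_1=\go$, such that
\begin{equation}\label{e:match}
\go_g=\go_{gH}\ \text{ on the half-space }p_g(H),\quad\text{for all }H\in\Des(g).
\end{equation}
Induct on $|g|$. For distinct $H,H'\in\Des(g)$, (\ref{e:sides}) and the inductive hypothesis show that $\go_{gH}$ and $\go_{gH'}$ both equal $\go_{gHH'}$ on $p_g(H)\cap p_g(H')$. So (\ref{e:match}) defines a cocycle on $U=\bigcup_{H\in\Des(g)}p_g(H)$. Let $\go_g$ be its composite with the retraction of Lemma \ref{l:extend}.

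\textbf{Step 2.} Put $n_g=\sum_\gs|\go_g(\gs)|^2Q^{d(p_g,\gs)}$. By Lemma \ref{l:bounded} and (\ref{e:lip}), the function $d(p_g,\cdot)$ varies by at most $c$ on each orbit of $W_{\Des(g)}$. These orbits have at most $N$ elements. So there is a constant $C_1$, depending only on $(W,S)$ and $Q$, such that for $g\neq1$,
\[
n_g\leq C_1\sum_{H\in\Des(g)}\ \sum_{\gs\subseteq p_g(H)}|\go_{gH}(\gs)|^2Q^{d(p_g,\gs)}.
\]
Write $h=gH$, so that $p_g=\gamma_Hp_h$ and $p_g(H)=\bar p_h(H)$. Summing over $g$ and using Lemma \ref{l:sum}, we obtain
\[
\sum_{|g|=j+1}n_g\leq C_1\sum_{|h|=j}\sum_\gs|\go_h(\gs)|^2\sum_{H:\ \gs\subseteq\bar p_h(H)}Q^{d(\gamma_Hp_h,\gs)}\leq C_2\sum_{|h|=j}n_h,
\]
where $C_2=C_1NQ/(Q-1)$. Neither $\go_g$ nor $C_2$ depends on $m$. Take $m$ so large that $\theta^2C_2<1$. Then
\[
f(\gs)=\sum_{g\in W^\sharp}\theta^{|g|}\go_g(\gs)\,u_g
\]
is a square summable cocycle with values in $\ell^2(G)$, since $\|f\|^2\leq\sum_g\theta^{2|g|}n_g<\infty$.

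\textbf{Step 3.} We check (\ref{e:condition}). Let $\gs\subseteq H$, and group the elements of $W^\sharp$ in pairs $\{h,hH\}$ with $|hH|>|h|$. Both half-spaces of $H$ contain $\gs$, so $\go_{hH}(\gs)=\go_h(\gs)$ by (\ref{e:match}). The pair therefore contributes $\theta^{|h|}\go_h(\gs)u_h(1+\theta u_H)$ to $f(\gs)$. By (\ref{e:u}), right multiplication by $a_H$ kills this. So $f\in\cF$.

\textbf{Step 4.} We show that $\bar f=\go$. Let $B=\{H_1,\dots,H_j\}\subseteq I(\gs)$, listed in gallery order, and let $g_i=H_1\cdots H_i$. We claim that $p_{g_i}$ is obtained from $o$ by reversing exactly those walls $J$ with $o(J)\subseteq o(H_l)$ for some $l\leq i$.

Assume this for $i-1$. The wall $H_i$ has not been reversed, since the gallery crosses it after $H_1,\dots,H_{i-1}$. If $J$ has been reversed, then $p_{g_{i-1}}(J)$ contains $v_\gs$, so it is not contained in $o(H_i)$. Hence $\gamma_{H_i}$ reverses exactly those $J$ which have not yet been reversed and satisfy $o(J)\subseteq o(H_i)$. This proves the claim.

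In particular, $p_{g_i}(H_i)=\bar o(H_i)$, which contains $\gs$. So $\go_{g_i}(\gs)=\go_{g_{i-1}}(\gs)$ by (\ref{e:match}), and thus $\go_{g_B}(\gs)=\go(\gs)$. By (\ref{e:b}),
\[
\bar f(\gs)=Q_m^{-\ell(\gs)}\sum_{B\subseteq I(\gs)}\theta^{2|B|}\go(\gs)=\go(\gs).\qedhere
\]
\end{proof}

\begin{Cor}\label{c:approx}
Assume $(V_k)$. For every $Q>1$ there is $Q'\in(1,Q)$ such that every $k$-cycle in $E_{Q'}$ is a limit, in $E_Q$, of boundaries of finite chains.
\end{Cor}
\begin{proof}
Take $m$ as in Proposition \ref{p:lift}, and so large that $Q'=Q_m$ is less than $Q$. A $k$-cocycle $\go\in L^2_Q$ equals $\bar f$ for a cocycle $f\in\cF$. By Lemma \ref{l:Facyclic}, $f$ is a limit of coboundaries. By Lemma \ref{l:down}, $\go$ is a limit of coboundaries in $L^2_{Q'}$. So $\go$ vanishes on every $k$-cycle in $E_{Q'}$. The $k$-cocycles in $L^2_Q$ are precisely the bounded functionals on the $k$-chains of $E_Q$ which kill all boundaries of finite chains. The Hahn--Banach theorem completes the proof.
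\end{proof}

\section{The weighted $\ell^2$-homology of $\gS$}\label{s:weighted}

\noindent\textbf{Cones.}
For $v\in W$, let $\gS_v$ be the union of the chambers $x\geq v$. A simplex $\tau$ lies in $\gS_v$ exactly when $v\leq v_\tau$. In that case $\gS_{v_\tau}\subseteq\gS_v$, and $d(v,\tau)$ differs from $\ell(\tau)-\ell(v)$ by at most $N$. For a chain $y$, put
\[
|y|_{Q,v}^2=\sum_\tau|y(\tau)|^2Q^{-d(v,\tau)}.
\]
Thus $|y|_{Q,v}$ is the norm of $v^{-1}y$ in $E_Q$.

\begin{Lem}\label{l:fold}
There is a simplicial retraction $\pi_v\colon\gS\to\gS_v$ such that $|\pi_vy|_{Q,v}\leq C|y|_{Q,v}$ for all chains $y$, with $C$ independent of $v$.
\end{Lem}
\begin{proof}
Let $A$ be the set of walls which are adjacent to $v$ and separate $v$ from $o$. These are the maximal walls among those separating $o$ from $v$. So $A$ is a clique and $\gS_v=\bigcap_{H\in A}v(H)$.

For $H\in A$, consider the folding which fixes $v(H)$ and applies $r_H$ to $\bar v(H)$. It either fixes a given chamber or increases its length. Compose these foldings over all $H\in A$, and let $\pi_v$ be the $N$th iterate of the composite. Each round lengthens every chamber outside $\gS_v$, and chambers stay in their $W_A$-orbits, which have at most $N$ elements. So $\pi_v$ is a retraction onto $\gS_v$, and $\pi_v\tau\in W_A\tau$ for every simplex $\tau$. The bound follows from Lemma \ref{l:bounded} and (\ref{e:lip}).
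\end{proof}

Let $T$ be a linear map from finite $i$-chains to arbitrary $j$-chains. Call $T$ \emph{$Q$-outward} if there is a constant $\eta$ such that, for every $i$-simplex $\gs$, the chain $T\gs$ is supported in $\gS_{v_\gs}$ and $|T\gs|_{Q,v_\gs}\leq\eta$. We then say that $T$ has \emph{size} at most $\eta$. A $Q$-outward map is also outward for every larger value of $Q$.

\begin{Lem}\label{l:schur}
Suppose $q_s>Q$ for all $s\in S$. A $Q$-outward map of size at most $\eta$ extends to a bounded operator on $E_\bq$, of norm at most $C\eta$, where $C$ depends only on $(W,S)$, $Q$ and $\bq$.
\end{Lem}
\begin{proof}
For $x\in W$ and $e\geq0$, at most $(e+1)^N$ elements $v\leq x$ have $\ell(x)-\ell(v)=e$. Indeed, by Lemma \ref{l:clique} and Dilworth's theorem, the poset of walls separating $o$ from $x$ is a union of $N$ totally ordered subsets. The element $v$ is determined by the $e$ walls separating it from $x$, and these form a terminal segment of each subset.

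Put $\lambda=\min_sq_s/Q>1$. For $v_\gs\leq v_\tau$, write $e(\gs,\tau)=\ell(\tau)-\ell(\gs)$. Each chamber contains a fixed finite number of simplices, so the count above gives a constant $C'$ with
\[
\sum_{\gs:\ v_\gs\leq v_\tau}\lambda^{-e(\gs,\tau)}\leq C'\quad\text{for all }\tau.
\]
Also $q_{v_\tau}\geq q_{v_\gs}(\lambda Q)^{e(\gs,\tau)}$. For a finite chain $y$, the Cauchy--Schwarz inequality now gives
\begin{align*}
\sum_\tau|(Ty)(\tau)|^2q_{v_\tau}^{-1}
&\leq C'\sum_\tau\sum_{\gs:\ v_\gs\leq v_\tau}|y(\gs)|^2\,|(T\gs)(\tau)|^2\,\lambda^{e(\gs,\tau)}q_{v_\tau}^{-1}\\
&\leq C'\sum_\gs|y(\gs)|^2q_{v_\gs}^{-1}\sum_\tau|(T\gs)(\tau)|^2Q^{-e(\gs,\tau)}.
\end{align*}
The last inner sum is at most $Q^N\eta^2$.
\end{proof}

\noindent\textbf{An outward contraction.}

\begin{Proposition}\label{p:contract}
Assume $(V_k)$. For every $Q>1$ and $0\leq j\leq k$, there are $Q$-outward maps $h_j$, from $j$-chains to $(j+1)$-chains, such that
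\[
\partial h_j+h_{j-1}\partial=1,\qquad\text{where }h_{-1}=0.
\]
\end{Proposition}
\begin{proof}
Note that $(V_k)$ implies $(V_{k-1})$. We induct on $k$, proving the statement for all $Q$ at once. There is nothing to prove for $k=-1$.

Choose $Q''\in(1,Q)$, and let $Q'\in(1,Q'')$ be given by Corollary \ref{c:approx} applied to $Q''$. By induction, choose $Q'$-outward maps $h_0,\dots,h_{k-1}$. For a $k$-simplex $\gs$, put
\[
P\gs=\gs-h_{k-1}\partial\gs.
\]
This is a cycle. For each face $\tau$ of $\gs$ we have $\gS_{v_\tau}\subseteq\gS_{v_\gs}$ and $d(v_\gs,v_\tau)\leq N$. So $P$ is $Q'$-outward. In other words, the cycles $v_\gs^{-1}P\gs$ form a bounded subset of $E_{Q'}$.

The inclusion $E_{Q'}\to E_{Q''}$ is compact, since the ratio of the weights tends to zero at infinity. By Corollary \ref{c:approx}, for each $\eta>0$ there is therefore a \emph{finite} set of finite $(k+1)$-chains such that each $v_\gs^{-1}P\gs$ is within $\eta$, in $E_{Q''}$, of the boundary of one of them, say $c_\gs$. Define
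\[
g\gs=\pi_{v_\gs}(v_\gs c_\gs),\qquad R=P-\partial g.
\]
Since $\pi_{v_\gs}$ fixes $P\gs$, we have $R\gs=\pi_{v_\gs}(P\gs-v_\gs\partial c_\gs)$. By Lemma \ref{l:fold}, both $g$ and $R$ are $Q''$-outward, and $R$ has size at most $C\eta$ with $C$ independent of $\eta$.

By Lemma \ref{l:schur}, the maps $h_{k-1}$, $P$, $g$ and $R$ are bounded on $E_Q$. Moreover $\|R\|\leq\frac12$ once $\eta$ is small enough. By continuity, $P$ and $R$ take values in the cycles, and $P=1-h_{k-1}\partial$ is the identity on cycles. Put
\[
h_k=g(1-R)^{-1}P.
\]
The chain $y=(1-R)^{-1}P\gs=\sum_{i\geq0}R^iP\gs$ is a cycle. Hence
\[
\partial h_k\gs=\partial gy=(P-R)y=(1-R)y=P\gs,
\]
which is the required identity.

Each of $P$, $R$ and $g$ preserves the chains supported in any given cone. So $h_k\gs$ is supported in $\gS_{v_\gs}$. Finally, $h_k$ is bounded on $E_Q$, so
\[
\sum_\tau|(h_k\gs)(\tau)|^2Q^{-\ell(\tau)}\leq\|h_k\|^2Q^{-\ell(\gs)}.
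\]
Thus $h_k$ is $Q$-outward, as are $h_0,\dots,h_{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:transfer}]
Let $\bq>\bone$, and choose $Q$ with $1<Q<\min_sq_s$. By Lemma \ref{l:schur}, the maps of Proposition \ref{p:contract} are bounded on $E_\bq$. Their transposes are bounded on $L^2_\bq$, and
\[
h_j^t\delta+\delta h_{j-1}^t=1\quad\text{on $j$-cochains, for }j\leq k.
\]
Taking the inner product with a $j$-cochain $\go$ gives $\|\go\|\leq C(\|\delta\go\|+\|\delta^*\go\|)$. So the Laplacian $\delta^*\delta+\delta\delta^*$ is invertible in degree $j$, and in particular $\cH^j_\bq(\gS)=0$. The weighted Betti numbers are continuous in $\bq$, so this vanishing persists for all $\bq\geq\bone$.
\end{proof}

\begin{MTheorem}
Let $(W,S)$ be a Coxeter system whose nerve is a flag generalized homology $(n-1)$-sphere. Then $\cH^k_\bq(\gS)=0$ if $k<\frac n2$ and $\bq\geq\bone$, and also if $k>\frac n2$ and $\bq\leq\bone$. For $k<\frac n2$ and $\bq>\bone$, the weighted Laplacian on $k$-cochains is invertible.
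\end{MTheorem}
\begin{proof}
Let $k<\frac n2$, let $A$ be a clique, and let $i\leq k-|A|$. Then $W_A$ is finite by Lemma \ref{l:clique}, and $2i<n-|A|$. So $\cH^i(\gS^A)=0$ by Corollary \ref{c:flats}. Thus $(V_k)$ holds, and Theorem \ref{t:transfer} gives both assertions for $k<\frac n2$. The assertion for $k>\frac n2$ follows by weighted Poincar\'e duality.
\end{proof}

\end{document}
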